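# An Almost-Linear Excluded Planar Minor Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar graph on $n$ vertices is a minor of every graph of treewidth at least $n^{1+o(1)}$. The exponent is optimal. For the $g\times g$ grid the threshold is $g^{2+o(1)}$, improving the sixth-power bound of Hajiaghayi [Haj26]. For general planar graphs the theorem goes beyond the usual reduction to a square grid, which cannot give a subquadratic bound.

The main ingredient is a dichotomy. A graph of treewidth $k$ contains either a grid of side $k^{1-o(1)}$, or every graph on $k^{1-o(1)}$ vertices that embeds in a prescribed orientable surface. The proof divides the treewidth among many subgraphs with almost no loss, and joins them by channels that may be much narrower.

## 1. Introduction

How large can the treewidth of a graph be if it excludes a given planar graph $H$? Let $f(H)$ be the least treewidth that forces an $H$ minor, and write $f(g)$ when $H$ is the $g\times g$ grid. Robertson and Seymour showed that $f(H)$ is finite exactly when $H$ is planar [RS86]. General bounds have been obtained in two steps: place an $n$-vertex graph $H$ in a grid of side $O(n)$ [RST94], and then force that grid.

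**The quantitative gap.** Robertson, Seymour, and Thomas showed that $f(g)=\Omega(g^2\log g)$ [RST94]. Chekuri and Chuzhoy gave the first polynomial upper bound [CC16], and Chuzhoy and Tan lowered its exponent to nine [CT21]. Hajiaghayi recently obtained exponent six, with a randomized polynomial-time algorithm [Haj26]. This gives $f(H)=\widetilde O(n^6)$ for all planar $H$. Better bounds are known for special families; see [GHOR25].

The first step has a loss of its own. A graph made of $n/3$ nested triangles needs a grid of side $\Omega(n)$. Even an optimal excluded-grid theorem would therefore give only $O(n^2\log n)$ by this route. We remove the polynomial losses of both steps.

**Theorem 1.1 (Almost-linear excluded planar minor theorem).** *For every $\varepsilon>0$ there is a constant $C$ such that every graph of treewidth at least $Cn^{1+\varepsilon}$ contains every planar graph on $n$ vertices as a minor. In particular, $f(g)=g^{2+o(1)}$.*

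Since $f(H)\ge n-1$ for every $H$, the exponent cannot be improved. We do not reach $O(n\log n)$, which would be best possible. Unlike the theorem of [Haj26], ours is existential, and we claim no running time.

**The dichotomy.** Theorem 1.1 follows from the case of the sphere in the next statement.

**Theorem 1.2.** *Fix $\varepsilon>0$ and an orientable surface $\Sigma$. For all large $k$, a graph of treewidth at least $k$ contains as a minor either the grid of side $\lfloor k^{1-\varepsilon}\rfloor$, or every simple graph on at most $k^{1-\varepsilon}$ vertices that embeds in $\Sigma$.*

**Earlier techniques.** Our frames generalize the path-of-sets systems of [LS15, CC16]. The benefit of making attachments narrower than the main structure is a central point of [Haj26]. Minimal partitions into well-linked clusters, and their random colorings, follow [CC16]. Our rooting argument adapts [RS95, MSW17], and Lemma 6.2 adapts the entropy analysis [KKOV07] of the cut-matching game [KRV09].

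The closest predecessor of Theorem 1.2 is due to Gorsky, Stamoulis, Thilikos, and Wiederrecht [GSTW25]. It gives a linear grid, with graphs on $\Omega(k^{1/2304})$ vertices in the second outcome. We use their theorem in our proof.

**Organization.** Section 2 outlines the argument. Sections 4 and 5 introduce frames and towers, and embed graphs in towers. Section 6 finds wide channels in expanders. Sections 7 and 8 construct towers. Section 9 completes the proof, and Section 10 discusses what remains open.

## 2. Our approach and techniques

### 2.1 Large hosts and narrow channels

A planar graph can be cut into about $n/r$ pieces of size $r$, each with about $\sqrt r$ boundary edges. We put each piece in a separate *cell*, which is a thickened surface of width about $r$. Its handles give access to the holes of the piece. If two cells are joined by $r$ disjoint paths, the Erdős–Szekeres theorem orders $\sqrt r$ of them. This is the number we need.

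The cells are arranged recursively. One subgraph is replaced by $q^2$ smaller ones, and one channel of $w$ paths by $\Omega(q)$ channels of $\Omega(w/q^2)$ paths. We call the resulting structure a *tower*. The subgraphs must inherit almost all the treewidth, because losses in their size multiply from level to level. The channels need only match the size of the graph that will finally be embedded. Their loss is paid once.

### 2.2 Where cells come from

Each graph contains many large subgraphs joined in the pattern of a clique or a grid. If many of them have no large grid, we recurse. Otherwise we try to glue their grids. Successful gluing gives either a larger grid or a surface of high genus, and the latter is a cell.

Gluing can fail because two grids are joined by a permutation with no long monotone subsequence. We treat such a pair by a second recursion. In both recursions, the edges of a subgraph may be scattered among too many neighbors to form channels. We then split the subgraph and reconnect its parts until wide channels appear.

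## 3. Preliminaries and external ingredients

Fix a small $\varepsilon>0$ and the surface $\Sigma$. Let $k$ be large and put $\ell=\log_2k$. We use scales
$$N_0\ll N_1\ll N_2\ll K\ll L\ll k^{\delta}\ll N_3\ll N_4\ll N_5\ll K'\ll L'\ll k^{\varepsilon}.\tag{1}$$
Each is a fixed positive power of $k$. Here $a\ll b$ means $a^C\le b$ for a sufficiently large constant $C$. This constant depends on $\varepsilon$ and, to the left of $k^\delta$, also on $\delta$.

The symbols $\widetilde O,\widetilde\Omega,\lesssim,\gtrsim$ hide fixed powers of $\ell$. We omit integer rounding. Every graph that we partition into nodes has maximum degree at most four and $k^{O(1)}$ vertices. Write $\operatorname{gr}(G)$ for the largest side of a grid minor of $G$.

**Tangles.** We use the basic theory of [RS91]. A separation $(A,B)$ has order $|A\cap B|$. A tangle $\mathcal T$ of order $\theta$ declares one side of each separation of order less than $\theta$ to be *small*, so that no three small sides cover the graph. A tangle of a subgraph or minor induces one of the whole graph. Two tangles *agree up to $x$* if both have order at least $x$ and they orient all separations of order less than $x$ alike. Deleting a small side $A$ of order $j$ leaves a tangle $\mathcal T-A$ of order $\theta-j$.

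A set $Z$ of at most $\theta$ vertices is *independent* if no small side of order less than $|Z|$ contains it. These sets form a matroid of rank $\theta$. A small side of order $j$ contains at most $j$ vertices of an independent set, and its deletion lowers ranks by at most $j$. If $Z$ is independent and $|Z|<\theta$, there is a unique maximal small side of order $|Z|$ containing it. This is its *closure*, and every vertex outside it extends $Z$.

**Linked sets.** A multiset $T$ is *$\beta$-linked* if every separation satisfies
$$|A\cap B|\ge\beta\min\{|T\cap A|,|T\cap B|\}.$$
It defines a tangle of order $\Omega(\beta|T|)$, whose small sides of order $j$ contain at most $j/\beta$ members of $T$. Hence any $x$ members include an independent set of size $\Omega(\beta x)$. Independent sets are $1$-linked. Treewidth, maximum tangle order, and the maximum size of a $1$-linked set agree up to constant factors.

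**Nodes.** A *node* is a part of a vertex partition. Its *size* is the number of edges leaving it, including any half-edges attached to mark terminals. Its *ends* are the inner endpoints of these edges. The *volume* of a set of nodes is the sum of their sizes.

A node is *$\alpha$-well-linked* if each cut inside it has at least $\alpha$ times as many edges as there are ends on its poorer side. Its ends are then $\Omega(\alpha)$-linked. A set of nodes has *conductance $\phi$* if each bipartition is crossed by at least $\phi$ times the smaller volume. The number of edges between two nodes is their *multiplicity*.

We *round* a cut by moving each node to the side holding most of its ends. For $\alpha$-well-linked nodes, a cut with $j$ edges becomes one with $O(j/\alpha)$ edges, and at most $j/\alpha$ ends move. In particular, conductance $\phi$ makes the multiset of all ends $\Omega(\alpha\phi)$-linked.

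**External results.** An *expander* means a subcubic graph whose edge expansion is at least a fixed small constant.

- **(E1)** A graph of treewidth $t$ has a subcubic minor with $O(t^4)$ vertices and treewidth $t/\operatorname{polylog}t$ [CC15]. It also has two disjoint subgraphs joined by $t/\operatorname{polylog}t$ disjoint paths, internally avoiding both, whose ends are $1$-linked in each [CC16].
- **(E2)** A $K_r$-minor-free graph has treewidth $O(r^2\operatorname{gr}(G)+r^{2304})$ [GSTW25] and average degree $O(r^2)$ [Kos84].
- **(E3)** Planar graphs have treewidth $O(\operatorname{gr}(G))$. A plane graph with $s$ vertices and edges is a minor of a grid of side $O(s)$ [RST94]. Roots on its outer face can be placed at prescribed top-row vertices in the same cyclic order, by the standard visibility drawing [TT86].
- **(E4)** A graph with $m$ vertices, maximum degree $d$, and edge expansion $\phi\le1$ contains every graph with $m(\phi/(d\log m))^{O(1)}$ vertices and edges as a minor [CN19]. Repeatedly splitting sparse cuts divides nodes of total volume $V$ into sets of conductance $\phi$, cutting $O(\phi V\log V)$ edges. Deleting a sufficiently small fraction of an expander leaves a subgraph of constant expansion on half its vertices [SW19].
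- **(E5)** A permutation of length $v\ge j^2$ has $j$ blocks of $\Omega(v/j^2)$ entries that occupy disjoint intervals in both coordinates, in increasing or decreasing order [SZ].
- **(E6)** Two graphs embedded in a closed surface can be superimposed, after a homeomorphism, with polynomially many crossings in their sizes and the genus [Neg01, FHM].
- **(E7)** An $s$-vertex triangulation of the sphere has a simple cycle separator of length $O(\sqrt s)$, balanced for given vertex weights [Mil86]. On any other surface it has a noncontractible cycle of that length [AH78]. A bounded-degree $s$-vertex graph on a fixed surface has a grid layout, with crossings, of area $O(s\log^2s)$ [GHT84, Lei80].
- **(E8)** Unit demands satisfying the cut condition in an $s$-vertex graph can be routed on paths with congestion $O(\log s)$, by [LLR95] and randomized rounding.

We also use the matrix Chernoff bound [Tro12], and the Chernoff bound for sums in which each independent variable affects few terms [GLSS15].

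### 3.1 Controlling a tangle

**Lemma 3.1 (Control subgraph).** *Let $T$ be $1$-linked in $G$, and let $G'$ be a minimal induced subgraph containing $T$ in which it is $1$-linked. Then $\operatorname{tw}(G')=\Theta(|T|)$. If $T$ is a maximum independent set of a tangle $\mathcal T$, every tangle of $G'$ of order $2x$ agrees with $\mathcal T$ up to $x$.*

In the second case we call $G'$ a *control subgraph* of $\mathcal T$.

*Proof.* We show that no tangle of $G'$ has a small side containing $T$. Otherwise choose such a separation $(A,B)$ with $A$ maximal, and take $z\notin A$. Since $T$ is not $1$-linked in $G'-z$, there is a separation $(C,D)$ with
$$z\in C\cap D,\qquad |C\cap D|\le\min\{|T\cap C|,|T\cap D|\}.$$
Linkedness gives $(C\cap A,D\cup B)$ order at least $|C\cap D|$. By submodularity, $(C\cup A,D\cap B)$ has order at most $|A\cap B|$. Maximality of $A$ makes $D\cap B$ small. Similarly $C\cap B$ is small. These two sides and $A$ cover $G'$, a contradiction.

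Thus $G'$ has no tangle of order above $|T|$. For the last assertion, suppose the two tangles disagree on a separation of order $j<x$. Its $\mathcal T$-small side contains at most $j$ vertices of $T$. Adding them to the separator gives the other tangle a small side containing $T$. ∎

### 3.2 Partitions and cores

A *thin expander of conductance $\phi$* is a set of at least two well-linked nodes, of conductance $\phi$, in which each multiplicity is at most $(\phi/\ell)^7$ times the smaller of the two sizes.

**Lemma 3.2 (Cores).** *Let $0<\xi\le1/100$ and $\eta=(\xi/\ell)^{30}$. Call a vertex set admissible if it has size at most $b$ or at most $n_0$ vertices; we allow $n_0=0$. Suppose there is an admissible partition of volume $V$. Then there is one of volume at most $2V$ into $\Omega(\eta)$-well-linked nodes, together with disjoint cores, such that:*

1. *Each core is a node of size above $b/2$, or a thin expander of conductance $\xi/\ell^2$ and volume above $b$ whose nodes have size at most $b/2$.*
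2. *All other nodes have size at most $b/2$, and any set $\mathcal S$ of them has at most $\xi\operatorname{vol}(\mathcal S)$ edges between its members.*

*Proof.* Minimize the sum of $\operatorname{size}(X)^{1+\eta}$ over admissible partitions. This sum is within a factor $1+O(\eta\ell)$ of the volume.

Suppose a node splits along $e$ edges, with $a>e$ ends on the poorer side. Both parts are admissible, and the sum changes by $O(e)-\Omega(\eta a)$. Hence $e=\Omega(\eta a)$. Merging two nodes of size at most $b/2$ shows that their multiplicity is $O(\eta\ell)$ times the smaller size. Merging a set $\mathcal S$ of volume at most $b$ shows that it has $O(\eta\ell)\operatorname{vol}(\mathcal S)$ edges between its members.

Take the nodes of size above $b/2$ as cores. Among the rest, add a maximal disjoint family of sets of at least two nodes with conductance $\phi=\xi/\ell^2$. These sets are thin. No node holds half the volume of such a set, since the remaining nodes would send it too few edges. The set therefore has at least $\phi\operatorname{vol}/2$ internal edges, so its volume exceeds $b$. Item 2 follows from maximality and (E4). ∎

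## 4. Frames and rooted tiles

A *frame* of width $w$ with connected *pattern* $P$ consists of disjoint subgraphs $X_u$, $u\in V(P)$, each with a tangle. We again call them nodes. Each edge $uv$ of $P$ has a *channel*: a matching of $w$ edges between $X_u$ and $X_v$ whose ends are independent in each of the two tangles.

We freely contract connecting paths to edges. A frame in a minor lifts to the original graph by taking preimages. A tangle *carries a frame at width $x$* if the frame has width at least $x$ and its node tangles agree with the given tangle up to $x$.

We record four elementary facts.

- **(F1)** All node tangles agree up to $w$. Indeed, a separation distinguishing adjacent nodes leaves an end of each channel edge on the small side of its own node. Consequently, every connected minor of the pattern is the pattern of a frame of the same width. A merged node may use the tangle of any constituent.
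- **(F2)** If the pattern has maximum degree four, channels can be shrunk to $w/9$ edges so that all ends at each node are jointly independent. Choose the edges greedily; the two current closures block at most $8w/9$ edges of a channel.
- **(F3)** Two $\alpha$-well-linked nodes of multiplicity $x$ have a channel of width $\Omega(\alpha^2x)$.
- **(F4)** For a pattern of bounded degree, a separation of order $j$ induces a pattern cut with $O(j/w)$ edges: put each node on its large side, or arbitrarily if it contains $w$ separator vertices. Thus the frame has treewidth $\Omega(w\operatorname{tw}(P))$. If $P$ is an expander, all channel ends together are $\Omega(1)$-linked.

A *tile* is a grid with distinguished *ports* in its top row and at least as many rows as ports. The ports are independent in the grid tangle. In a *tile frame*, the nodes are tiles and the channels end in disjoint intervals of ports.

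We often use *interval selection*: given $j$ classes of points on a line, there are disjoint intervals containing a $1/j$ fraction of the respective classes. Sweep until one class reaches its quota, discard that class, and repeat. In particular, a connected subcubic minor of the pattern of a tile frame gives a tile frame of width $\Omega(w)$.

A channel between tiles is *monotone* if it preserves or reverses the order of the ports. A tile frame with monotone channels is a *ribbon frame*. Viewing tiles as discs and channels as bands, and capping the boundary circles, gives its *surface*. If this surface is a sphere, the frame is a planar graph.

### 4.1 Attaching terminals

Let $P$ be a connected graph with $p$ distinguished *entries*. A *bouquet of $P$* is a frame whose pattern has a hub, $1000$ gates, and $1000$ copies of $P$. Each gate is adjacent to the hub and to the entries of its own copy.

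**Lemma 4.1 (Rooting a bouquet).** *Suppose $\mathcal T$ carries a bouquet at width $100w$, where $w\ge p$. Let $Z$ be independent in $\mathcal T$, with $|Z|\le w$. One can choose a copy of $P$ and delete small sides of total order $d\le|Z|/1000$ from its nodes so that the following holds. All but $2d$ vertices of $Z$ have disjoint paths to its entries, otherwise avoiding what remains of the copy. Each entry receives at most $2w/p$ paths, at independent ends of its gate channel.*

*Proof.* Let $M$ be the union of the nodes and channels. Pass to an edge-minimal supergraph of $M$ in which $Z$ is independent for the induced tangle. Let $(A,B)$ give the closure of $Z$, and put $S=A\cap B$. Menger's theorem links $Z$ to $S$ inside $A$.

Every edge with an end $z\notin A$ belongs to $M$. Otherwise its deletion would create a small side of order below $|Z|$ containing $Z$. Adding $z$ to that separator would put $z$ in the closure.

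Choose a gate $X$ that, together with its copy, contains $d\le|Z|/1000$ vertices of $S$. Delete $A$ from these nodes. Since $S$ is independent, there are $|S|$ disjoint paths from $S$ to $X-A$. They meet $A$ only at their first vertices, so their edges lie in $M$. All but $d$ of them therefore enter $X$ through its hub channel without meeting the copy.

In each entry channel, all but $d$ edges have ends that remain independent in the entry. From these edges choose $\lceil w/p\rceil$ per entry, greedily, so that their gate ends and the arrival vertices are jointly independent in $X$. All but $d$ of these vertices remain independent in $X-A$. They are $1$-linked there, which extends at least $|Z|-2d$ paths to the entries. ∎

**Corollary 4.2 (Rooted tiles).** *If the bouquet is a ribbon frame and $p=1$, then $99\%$ of $Z$ can be joined to one interval of ports of the entry tile, while preserving the copy as a ribbon frame of width $w$. In particular, if $\mathcal T$ agrees with the tangle of a grid minor up to $C|Z|$, for a large absolute $C$, then $99\%$ of $Z$ are the ports of a tile minor.*

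*Proof.* Discard the rows and columns that meet the separator, together with the paths ending in those columns. For the second assertion, a grid contains a planar bouquet of $K_1$ of linear width. A small side of order $j$ in a grid has treewidth $O(j)$. So any tangle of a grid agrees with the grid tangle up to a constant fraction of its order. ∎

**Corollary 4.3 (Attaching hosts to a clique).** *Suppose a tangle of $O$ carries a $K_{3000p}$-frame at width $100px$, where $x\ge2p$. Let $p$ disjoint subgraphs outside $O$, each with a tangle, have $x$ edges each to $O$. Assume that the ends are independent in each subgraph and jointly independent in $O$. Then $p/10$ of these subgraphs, with their tangles, extend to the nodes of a complete frame of width $x/(2p)$.*

*Proof.* Apply Lemma 4.1 to a bouquet of $K_p$ in which every vertex is an entry. Match subgraphs to entries greedily. Fewer than $p/10$ matched pairs block at most $0.3px$ paths, so some unmatched pair has at least $x/(2p)$ paths. Finally merge the matched pairs using (F1). ∎

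### 4.2 Cells

Put $h=\ell^{C_0}$ for a large absolute constant $C_0$, and $\gamma=2000h^2$. A *cell* is a ribbon bouquet of $K_h$, with one entry, whose surface is orientable.

**Lemma 4.4 (Genus gives a cell).** *A ribbon frame of width $x$ with $m$ channels and Euler genus at least $\gamma$ carries a cell at width $x/(mh)^{O(1)}$.*

*Proof.* The pattern of a cell embeds in the surface with an orientable neighborhood. By (E6), it can be drawn with $(mh)^{O(1)}$ crossings with the dual of the given pattern. The dual edges cut this drawing into plane graphs of polynomial size, one for each tile.

Divide the tiles into square blocks and apply (E3) to the grids of blocks. This realizes the vertices by tiles and the edges by strips of $x/(mh)^{O(1)}$ parallel paths. Monotonicity joins the strips in the required order. The tangles agree as in Corollary 4.2. ∎

## 5. Embedding graphs in towers

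**Definition 5.1.** A tangle is a *tower of width $w$ and empty type* if $w\ge h$ and it carries a cell at width $400w$.

Let $q\ge N_0^{1/3}$ be a power of two. A tangle is a *tower of width $w$ and type $(q,\tau)$* if it carries, at width $400w$, a bouquet of the $q\times q$ grid with the top row as entries, subject to one condition. For the tangle $\mathcal T_u$ of each grid node and each small side $A$ of order at most $w$, the tangle $\mathcal T_u-A$ is a tower of width $w/(12q^2)$ and type $\tau$.

A tangle that agrees with a tower up to $400w$ is itself such a tower. For $w\le k$, towers have bounded depth and there are $\ell^{O(1)}$ types.

**Lemma 5.2 (Adding a level).** *There is $\Lambda=\ell^{O(1)}$ with the following property. Suppose $\mathcal T$ carries, at width $400w$ with $w\le k$, a frame with $N\ge N_0/100$ distinguished nodes, called hosts. Suppose that:*

1. *The pattern is complete, or it is a grid whose hosts lie in distinct columns and outside the top $N$ and bottom $N$ rows. Horizontal edges are needed only in those rows.*
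2. *After deletion of any small side of order at most $\Lambda w$, each host tangle is a tower of every width in $[w/N,\Lambda w/N]$.*

*Then $\mathcal T$ is a tower of width $w$.*

*Proof.* Let $s$ bound the number of types. Choose $q$ with $q^2=\Theta(N/(s\ell))$, and put $w'=w/(12q^2)$.

Each host has a type of width $w'$ that survives the deletion of every small side of order at most $w$. Otherwise take one offending side for each type. Their union is a small side of order at most $sw$, contrary to item 2. Keep $N/s$ hosts of a common type.

The bouquet pattern is planar and has $O(q^2)$ vertices. By (F1), it suffices to find it as a minor with a retained host in every branch set. This is immediate for a clique.

For a grid, subdivide the bouquet pattern to obtain a two-page drawing of size $O(q^2)$. Assign its vertices to the host columns in order. Give each arc its own row above or below the hosts, with inner arcs nearer to them. Represent a vertex by the segment of its column that contains its host and reaches its arcs. ∎

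**Lemma 5.3 (Division into discs).** *Let $H$ be a subcubic graph on $\Sigma$ with $n=k^{O(1)}$ vertices, and let $r\ge\ell^4$. The surface can be assembled from $\widetilde O(1+n/r)$ discs, each with $\widetilde O(1)$ sides, by gluing sides in pairs. Each disc contains $\widetilde O(r)$ vertices and edge segments of $H$. A side glued to a different disc is crossed $\widetilde O(\sqrt r)$ times. The logarithmic exponents are absolute.*

*Proof.* This is the two-phase division of [Fre87], carried out with curves. Given a region, regard the crossings of $H$ with its boundary as vertices. Fill each hole with a wheel and triangulate. A cycle from (E7) can be perturbed to a closed curve that meets each hole in at most one arc. If the region has $s$ vertices, the curve crosses $H$ only $O(\sqrt s)$ times.

Boundedly many noncontractible cuts make all regions planar. Next, in rounds, cut each region with more than $r$ vertices by a balanced separator. A round multiplies the total number of vertices by $1+O(r^{-1/2})$, and there are $O(\ell)$ rounds. This uses $\widetilde O(n/r)$ cuts and creates $\widetilde O(n/\sqrt r)$ crossings.

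Then cut each region with more than $\ell\sqrt r$ boundary crossings, balancing those crossings. A round multiplies their total by $1+O(1/\ell)$. Again there are $O(\ell)$ rounds and $\widetilde O(1+n/r)$ cuts.

A cut adds at most one hole to a region. So each final region has $O(\ell)$ holes, and its own cuts give it $O(\ell^2)$ sides. Slit it to a disc along arcs between its holes, each arc crossing each edge segment at most once.

A side may have been divided into $j$ parts by cuts on its other side. Insert $j-1$ triangles containing only edge segments, each splitting off one part. Every cut made $O(\ell)$ corners, so $\widetilde O(1+n/r)$ triangles suffice. ∎

**Theorem 5.4.** *A graph with a tower of width $W\le k$ contains every simple graph on $\Sigma$ with at most $W/\ell^{O(1)}$ vertices as a minor.*

*Proof.* **Flatten the tower.** We maintain a frame of width $w$ whose nodes are towers of width $w$ and a common type. Its pattern $Q$ has maximum degree four, and the ends at each node are jointly independent. Also, $V(Q)$ is identified with the vertex set of a square grid whose edges can be routed in $Q$ with bounded congestion. Start with one node.

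Suppose the type begins with $q$. Apply Lemma 4.1 in each node to its at most $4w$ channel ends. Each old channel retains $0.9w$ paths between entries of the two chosen copies. Each entry receives at most $8w/q$ paths.

For each old channel, greedily choose $q/1000$ pairs of entries, never reusing an entry. Used entries block at most $0.064w$ of its paths. Hence we can always choose a pair joined by at least $0.8w/q^2$ paths.

The chosen copies and these new channels form the next frame. By (F2), it has the required independence at width $w/(12q^2)$. Refine the square grid by a factor $q$. Route the $q$ edges between adjacent blocks along the old route, spreading them over the new channels. Inside a $q\times q$ grid, any boundary demands of bounded degree can be routed with bounded congestion. So the invariant is preserved.

After boundedly many steps, every node carries a cell at width $400w$, where $w\ge h$ and $|V(Q)|w=\Omega(W)$.

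**Order the channels.** Apply Corollary 4.2 in each node. Interval selection at both ends, followed by the Erdős–Szekeres theorem, leaves $\Omega(\sqrt w)$ monotone edges in each channel.

Orient each retained copy of $K_h$. Call a channel *straight* if it respects the two orientations, and choose the orientations to maximize the number of straight channels. Reversing all copies on one side of a cut shows that at least half of every cut is straight. By (E8), the square grid can be routed on straight channels with congestion $O(\ell^2)$.

**Place the graph.** By splitting vertices, we may assume that the target $H$ is subcubic. Apply Lemma 5.3 with $r=w/\ell^C$, for a large absolute $C<C_0-4$. The adjacency graph of the discs embeds in $\Sigma$. By (E7), after splitting its vertices of large degree, we can assign the discs to distinct nodes and route their adjacencies with congestion $\widetilde O(1)$. Give each route its own interval of $\widetilde O(\sqrt r)$ edges in each channel it uses.

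Inside a copy of $K_h$, lead the arriving intervals into distinct channels of the entry tile. Use (E3) to draw the assigned disc in a second tile, with its sides leading into distinct channels. For large $C_0$, each interval and each side thus reaches a private vertex of $K_h$. Join those that must be identified through the edge between their private vertices.

All identifications respect orientation, as do those in $\Sigma$. We have therefore constructed a model of $H$. ∎

## 6. Wide channels in thin expanders

**Lemma 6.1 (Coloring).** *Consider a thin expander of conductance $\phi$ with $\alpha$-well-linked nodes. Color its nodes independently with $r\le\ell^4/\phi$ colors. With high probability, each node sends an $\Omega(\phi/r)$ fraction of its size to each color. Moreover, the ends of the nodes of each color are $(\alpha\phi/r)^{O(1)}$-linked in their union.*

*Proof.* Keep only the edges of a maximum cut between the nodes. This retains half of every cut. Let $B$ be the degree-normalized bipartite adjacency matrix, and let $B_0$ be obtained by removing its top singular component. Cheeger's inequality gives $\|B_0\|\le1-\phi^2/8$. Thinness bounds the squared norms of its rows and columns by $O(\phi^6/\ell^7)$.

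Apply the matrix Chernoff bound first to the columns of one color and then to its rows. The resulting submatrix of $B_0$ has norm at most $(1-\phi^2/16)/r$. By the ordinary Chernoff bound, every degree toward a color is within a factor $1\pm\phi^2/100$ of its expectation.

The normalized matrix of the color class thus differs from a rank-one matrix by at most $1-\Omega(\phi^2)$ in norm. So the class has conductance $\Omega(\phi^2)$ with respect to its own degrees. Rounding cuts proves the linkedness. ∎

A *network of scale $v$* is a graph divided into $\widetilde\Omega(1)$-well-linked nodes, of conductance $\widetilde\Omega(1)$, whose sizes are within polylogarithmic factors of $v$. It is *wide* if every nonzero multiplicity is at least $v/N_0^5$. It is *scattered* if every multiplicity is $\widetilde O(v/N_0^5)$.

**Lemma 6.2 (Reconnecting hubs).** *Let $r=\ell^3$. Suppose $G_1,\dots,G_r$ and some $\widetilde\Omega(1)$-well-linked nodes, called hubs, are pairwise disjoint. A token consists of a hub and one edge from it to each $G_i$. Suppose there are $M$ edge-disjoint tokens, at most $M/N_0$ per hub, whose ends are $\widetilde\Omega(1)$-linked in every $G_i$. Then some of the hubs, joined by disjoint paths, form a wide or scattered network of volume $\widetilde\Omega(M)$.*

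*Proof.* Let the ends be $\beta$-linked, and keep each token with probability $\beta$. Divide a spanning tree of $G_i$ into subtrees with $\Theta(1/\beta)$ original ends each. With high probability each contains $O(\ell)$ retained ends. The poorer side of a separation of order $j$ meets $O(j)$ subtrees. The retained ends are therefore $\Omega(1/\ell)$-linked.

Restrict to hubs whose token counts lie in one dyadic interval $[v,2v]$, losing another logarithmic factor. Reuse $M$ for the number of tokens.

We build two graphs on the hubs, one wide and one scattered. Call a bipartition *weak* for one of them if each side has at least $M/3$ tokens and at most $M/\ell^2$ edges cross it. Suppose both graphs have weak bipartitions. Two opposite quadrants of these bipartitions have at least $M/6$ tokens each. Use a fresh $G_i$ to join $\Omega(M/\ell)$ of those tokens by disjoint paths.

A path is wide if at least $v/N_0^5$ paths of this round join the same two hubs. Otherwise it is scattered. Add the more numerous kind to its graph, as a matching on tokens.

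To bound the number of rounds, associate a random walk with each graph. It starts at a uniform token and, for each matching in turn, tosses a coin to decide whether to follow it. Consider the entropy of its position conditional on its start. A new matching increases this entropy by the information that the start and the new position give about the new coin.

Before that step, the walk has crossed the weak bipartition with probability at most $\ell^{-2}$. It is at a newly matched token with probability $\Omega(1/\ell)$. In that event, the sides of the start and the new position reveal the coin with error $O(1/\ell)$. The entropy thus rises by $\Omega(1/\ell)$. It never exceeds $\log_2M$, so there are $O(\ell^2)$ rounds.

One graph finally has no weak bipartition. Decompose it by (E4), cutting at most $M/\ell^2$ edges. One part holds at least $M/3$ tokens and is the required network. ∎

**Lemma 6.3 (Splitting one node).** *Let $N\ge N_0$. Suppose $X$ has $n$ vertices and a $1$-linked set $T$ of size $v\ge N^4$. Then $X$ contains disjoint pieces and $\widetilde\Omega(v)$ disjoint paths from $T$ to ends of the pieces, otherwise avoiding them. Each piece receives at least $v/N^3$ paths and is one of the following:*

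1. *a node with size at most $v/N$ or with at most $n/N$ vertices;*
2. *a thin expander whose nodes have size at most $v/N$.*

*All well-linkedness and conductance parameters are $\widetilde\Omega(1)$.*

*Proof.* By Lemma 3.1, we may assume that $\operatorname{tw}(X)=O(v)$. Mark $T$ by half-edges. Balanced separators give a partition of volume $O(Nv)$ into sets with at most $n/N$ vertices. Apply Lemma 3.2 with $b=v/N$, $n_0=n/N$, and $\xi=1/100$. There are $O(N^2)$ cores.

Suppose a union of nodes containing all cores has size at most $v/100$. Let $e$ count the edges between the other nodes. Their volume is at most $2e+1.01v$, so $e\le v/50$. We can divide these nodes to obtain a cut with at most $0.03v$ edges and at least $v/3$ terminals on each side. This contradicts linkedness.

Rounding and Menger's theorem now give $\widetilde\Omega(v)$ disjoint paths from $T$ to the cores. Discard the cores that receive fewer than $v/N^3$ paths. ∎

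An *$(m,w)$-expander* is a frame of width $w$ whose pattern is an $m$-vertex expander. Its tangle is the one given by (F4).

**Theorem 6.4 (Widening).** *Consider a thin expander of volume $V$, with well-linkedness and conductance $\widetilde\Omega(1)$. Suppose its nodes have size at most $v_0\le V/N_0^C$, for a large absolute $C$. Then it contains an $(m,w)$-expander with*
$$w\le v_0,\qquad mw\ge V/N_0^{O(1)},$$
*where the exponent is absolute. If the given nodes are tiles and their ends are ports, the output can be a tile frame whose ports are among the original ports.*

*Proof.* Color the nodes with $0,1,\dots,r$, where $r=\ell^3$. Use color $0$ as hubs and the other classes as $G_1,\dots,G_r$. Lemmas 6.1 and 6.2 give a network of volume $\widetilde\Omega(V)$.

Suppose the current network is scattered, has scale $v$, and has at most $n$ vertices in each node. It is a thin expander, and $v\gtrsim N_0^5$. In every node choose a $1$-linked set of $\widetilde\Omega(v)$ ends and apply Lemma 6.3 with $N=N_0$. For a tile, instead divide its ports into $N_0$ equal intervals and use the tiles beneath them.

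Now color the network with $0,\dots,r$, and let $G_i$ initially be class $i$. Consider a piece inside a node of color $0$. It has $x\gtrsim v/N_0^3$ paths to neighboring nodes, with $\widetilde O(v/N_0^5)$ going to any one neighbor. There are two cases.

- Half of these paths start in nodes of the piece that have at least $v/N_0^4$ paths each. Make those nodes hubs. With high probability, each has an $\Omega(1/r)$ fraction of its paths to every color. This gives $\widetilde\Omega(x)$ tokens.
- Otherwise the piece is a thin expander. Color its own nodes with $0,\dots,r$, and consider the paths starting in nodes with fewer than $v/N_0^4$ paths. Each inner or outer color choice affects at most $v/N_0^4$ of them. Hence $\Omega(x/r^2)$ paths join inner color $i$ to outer color $i$. Add these paths and inner class $i$ to $G_i$. Use inner color $0$ as hubs, and keep between $\widetilde\Omega(x)$ and $x$ tokens.

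In both cases the token ends can send $\widetilde\Omega(1)$ flow each, inside $G_i$, to the ends of the outer color class. They are therefore $\widetilde\Omega(1)$-linked. Lemma 6.2 gives another network of volume $\widetilde\Omega(V)$.

Each new hub has at most $\widetilde O(v/N_0)$ tokens or at most $n/N_0$ vertices. Keeping the more numerous kind of token reduces $vn$ by a factor $\widetilde\Omega(N_0)$. After boundedly many iterations the network is wide.

Its underlying simple graph has $\widetilde\Omega(V/v)$ vertices, maximum degree $\widetilde O(N_0^5)$, and expansion $\widetilde\Omega(1)$. By (F3), its edges give channels of width $\max\{1,v/N_0^6\}$. Apply (E4) and (F1), followed by interval selection in the case of tiles. ∎

**Lemma 6.5 (Dividing an expander).** *If $N_0\le q\le m^{2/5}$, an $(m,w)$-expander contains a $K_q$-frame of width $\widetilde\Omega(mw/q^2)$ whose nodes are $(\widetilde\Omega(m/q),\Omega(w))$-expanders. Tile frames give tile frames.*

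*Proof.* Take $q$ cubic expanders on $\widetilde\Omega(m/q)$ vertices and subdivide each edge once. Match $\widetilde\Omega(m/q^2)$ subdivision vertices between each two of them. By (E4), this graph is a minor of the pattern. Apply (F1) and (F4). ∎

## 7. Interfaces without a long monotone part

A *pair of order $v$* consists of two $v\times v$ tiles and a perfect matching between their top rows. It is *scrambled* if no $v^{1-\delta}/K$ matching edges are monotone.

**Theorem 7.1.** *Let $h\le w\le k$.*

1. *The tangle of a scrambled pair of order $v$ is a tower of width $w$ whenever $w\le v^{1-\delta}/L$.*
2. *The tangle of an $(m,v)$-expander of tiles with $m\ge N_0$ is a tower of width $w$ whenever $w\le m^{1-\delta/2}v^{1-\delta}/(LN_0^3)$.*

*Proof.* We prove both statements by induction on the number of ports. Every smaller pair or expander below has its ports among the original ports. A small side of order $j$ contains $O(j)$ original ports. So the smaller tangle agrees with the original one up to a constant fraction of its order. The same holds after deleting a small side of much smaller order.

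Fix a connected subcubic graph $R_0$ with $O(\gamma)$ vertices and Euler genus at least $\gamma$, such as a chain of subdivided copies of $K_{3,3}$.

**Small widths.** Suppose $w\le\sqrt K$. In a scrambled pair, use (E5) to choose $10\gamma$ blocks, say in increasing order. By Erdős–Szekeres, each contains $\widetilde\Omega(K)$ decreasing edges. These channels form a two-tile ribbon frame in which no two consecutive bands bound a face of length two. Euler's formula gives genus at least $\gamma$, and Lemma 4.4 applies.

In the expander we have $mv\ge L$. If $m\ge\sqrt L$, (E4) finds the cell as a minor of the pattern. Its branch sets contain distinct ports, so its tangle agrees as required. Otherwise $v\ge\sqrt L$. Pass to the pattern $R_0$ and make its channels monotone by Erdős–Szekeres. Then apply Lemma 4.4.

From now on $w>\sqrt K$, so every width requested by Lemma 5.2 is at least $h$.

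**Expanders.** If $m\ge N_0^3$, apply Lemma 6.5 with $q=N_0$. Deleting a small side of order $\Lambda w$ from a host destroys a constant fraction of the ports in only a negligible fraction of its tiles. By (E4), an $(\widetilde\Omega(m/N_0),\Omega(v))$-expander of tiles remains. Induction gives it towers up to width $\widetilde\Omega(wN_0^{\delta/2}/N_0)$. Lemma 5.2 applies.

If $m<N_0^3$, then $w\le v^{1-\delta}/L$. If some channel gives a scrambled pair, use statement 1. Otherwise every channel has $v^{1-\delta}/K$ monotone edges. The pattern contains $R_0$, so Lemma 4.4 gives a cell.

**Concentrated pairs.** By (E5), a scrambled pair contains two subpairs of order $v_1=\Omega(v)$ on disjoint intervals. Divide each side of the first into $N_1$ equal sectors, and each side of the second into $N_2$. At scale $N$, call two opposite sectors *heavy* if their multiplicity is at least $v_1/N^{1+\delta/4}$.

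Suppose that, in one of the subpairs, half the edges join heavy pairs. There is then a matching of $p=\Omega(N^{1-\delta/4})$ heavy pairs. In each, choose three blocks by (E5). The middle block is a pair of order
$$v'=\Omega(v/N^{1+\delta/4}),$$
which we call a host. Split each outer block into $p$ blocks by (E5) again.

We arrange the hosts in a grid pattern. In the second tile, join the outer blocks around each host by $p$ nested strips. In the first tile, join the right blocks of each host to the left blocks of the next by nested strips. This gives $p$ disjoint rows passing around all hosts. At each host their order is either a fixed order or its reverse.

Deeper in the first tile, take $p$ further horizontal strips. Vertical strips from each host meet both families of rows. Thus the hosts having the same row order lie in a frame as in Lemma 5.2, of width $v/N^{O(1)}$.

Put $\mu=(v'/2)^{1-\delta}/K$, and note that
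$$p\,(v'/2)^{1-\delta}=\Omega(N^{\delta/2}v^{1-\delta}).\tag{2}$$
Suppose half the hosts have no $\mu$ monotone edges. After deletion of a small side of order $\Lambda w$, each still contains a scrambled pair of order at least $v'/2$. At least $p/4$ of them have the same row order. Induction, (2), and Lemma 5.2 give the tower.

Otherwise we have a two-tile ribbon frame with $p/2$ bands of width $\mu$. If its genus were below $\gamma$, Euler's formula would put all but $O(\gamma)$ corners in faces of length two. The bands would then form $O(\gamma)$ monotone runs. By (2), one run would contradict scrambling. So Lemma 4.4 gives a cell at width $\mu/N^{O(1)}\ge400w$.

**Dispersed pairs.** It remains that, in both subpairs, half the edges join pairs that are not heavy. Regard each sector as a tile whose height equals its number of ports.

In the second subpair, the sector pairs of multiplicity at least $v/N_2^3$ form a graph of average degree $\Omega(N_2^{\delta/4})$. By (E2), it contains a $K_{N_1^2}$-frame of width $v/N_2^3$.

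In the first subpair, delete the heavy pairs' edges and decompose by (E4). For some $p\le N_1$, we obtain $p$ disjoint thin expanders, each of volume $\widetilde\Omega(v/p)$. Each has at least $N_1^{\delta/5}$ sectors. Theorem 6.4 finds in each an $(m',v')$-expander of tiles with
$$m'v'\ge v/(pN_0^{O(1)}),\qquad v'\le v/N_1.$$
By induction it has towers up to width
$$\frac{v^{1-\delta}}{L}\cdot\frac{N_1^{\delta/2}}{pN_0^{O(1)}}.$$
As above, this remains true after deletion of a small side of order $\Lambda w$.

If $p<N_0$, one of these expanders suffices. Otherwise, each thin expander has a sector in the first tile. Take $v/N_2^4$ edges from the bottom of that sector to the rest of the tile. Corollary 4.3 uses these edges and the clique in the second subpair to put $p/10$ of the expanders in a complete frame. Lemma 5.2 finishes the proof. ∎

## 8. A large grid or a tower

Define
$$\operatorname{val}(G)=\operatorname{tw}(G)/|V(G)|^{\varepsilon}.$$
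Call $G$ *extremal* if no subgraph has larger value. In the next two lemmas, $G$ is subcubic and extremal, with $n$ vertices and treewidth $t\ge L'$.

**Lemma 8.1 (A clique or an array).** *Every subgraph of $G$ of treewidth $\widetilde\Omega(t)$ contains a frame of width $t/N_5^{O(1)}$ of one of two kinds:*

1. *its pattern is $K_{N_4^4}$;*
2. *its pattern is a grid of side $q$, where $N_5/N_4^{O(1)}\le q\le N_5$, and its node tangles have order at least $t/q^{1+\varepsilon/4}$.*

*The exponents depend only on $\varepsilon$.*

*Proof.* Put $N=N_5$ and $b=t/N$. Mark a $1$-linked set of size $t'=\widetilde\Omega(t)$ by half-edges.

For $x=(CN)^{1/\varepsilon}$, deleting $O(xt)$ edges leaves parts with at most $n/x$ vertices. By extremality, they have treewidth at most $b/C$. For large $C$, splitting them further by separators balanced for their ends gives nodes of size at most $b$. The total volume is $tN^{O(1)}$.

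Apply Lemma 3.2 with $n_0=0$ and $\xi=N^{-\varepsilon/300}$. If some core is a thin expander, color it with $N_4^4$ colors. Lemma 6.1 and (F3) give outcome 1. Otherwise the cores are $p=N^{O(1)}$ nodes, with tangles of order at least $t/N^{1+\varepsilon/8}$.

**Absorb the other nodes.** In rounds, remove every non-core node that sends at most a $\sqrt\xi$ fraction of its size to the remaining non-core nodes. Each round multiplies the remaining volume by at most $2\sqrt\xi$. After $J=O(\varepsilon^{-2})$ rounds that volume is below $t'/100$, and we discard it.

Call an edge of a removed node *upward* if it leads to a core or to an earlier round. By linkedness, half-edges make up at most half the size of a node. So upward edges make up at least a third.

Process the rounds in order. Each node picks a random upward edge and joins the cluster at its other end; initially the clusters are the cores. Discard the node if that edge leads to a discarded node, or if less than a $\zeta$ fraction of its upward edges lead to the chosen cluster. The probability of being discarded is at most $Jp\zeta$. For a suitable $\zeta=N^{-O(1)}$, the newly discarded volume is below $t'/100$ with probability $0.9$.

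In one round, the expected volume joining a cluster is at most three times its current volume, and each contribution is at most $b$. With high probability every final cluster has volume $\widetilde O(b)$. Following upward edges through at most $J$ rounds, every end in a cluster can send $N^{-O(1)}$ flow to the ends of its core.

**Find the pattern.** Join two clusters in a graph $Q$ if their multiplicity is at least $t'/(100p^2)$. The preceding flows make $Q$ the pattern of a frame of width $t/N^{O(1)}$, with the core tangles.

The discarded nodes and omitted pairs account for at most $0.03t'$ edges. A separator of $Q$ balanced for the terminals must therefore have volume $\Omega(t')$. Hence $\operatorname{tw}(Q)=\widetilde\Omega(N)$. Apply (E2) and (F1). ∎

**Lemma 8.2 (Large hosts).** *For some $q$ with $N_3/10\le q\le N_5$, the graph $G$ contains a frame of width $t/N_5^{O(1)}$ whose pattern is $K_q$ or the $q\times q$ grid, and whose node tangles have order at least $t/q^{1+\varepsilon/4}$.*

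*Proof.* Take the two subgraphs $C_1,C_2$ of (E1). Apply Lemma 8.1 to a control subgraph of the tangle defined by the linkage ends in $C_2$. Outcome 2 is sufficient. So assume that this tangle carries a $K_{N_4^4}$-frame at width $t/N_5^{O(1)}$.

Apply Lemma 6.3 to $C_1$ with $N=N_4$. Restricting to one dyadic class gives $p\le N_4^3$ pieces, each with $\widetilde\Omega(t/p)$ paths to $C_2$. Each piece has a tangle of order $\widetilde\Omega(t/p)$. If $p\ge N_3$, retain $t/N_5^{O(1)}$ paths per piece with independent ends and apply Corollary 4.3.

If $p<N_3$, a piece has treewidth $\widetilde\Omega(t/N_3)$ and at least that many ends. By extremality, it cannot be of the first kind in Lemma 6.3. It is therefore a thin expander with nodes of size $O(t/N_4)$. Theorem 6.4 gives an $(m,w)$-expander with $mw\ge t/N_3^2$ and $m\ge N_4^{0.9}$. Apply Lemma 6.5 with $q=N_4^{1/3}$. ∎

**Theorem 8.3.** *Let $G$ be subcubic, with $k^{O(1)}$ vertices and treewidth at most $k$. Suppose that $\operatorname{gr}(G)<\operatorname{val}(G)/K'$. For every $w$ with $h\le w\le\operatorname{val}(G)/L'$, some tangle of $G$ of order at least $800w$ is a tower of width $w$.*

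*Proof.* We use induction on $n=|V(G)|$, and may assume that $G$ is extremal. By (E2), it contains a clique minor on $(K')^{\Omega(1)}$ vertices. This contains the required cell when $w\le N_5^2$. So assume $w>N_5^2$.

Take the frame of Lemma 8.2, and put
$$y=\operatorname{val}(G)\,q^{\varepsilon/5-1}.$$
At most $\sqrt q$ nodes have more than $n/\sqrt q$ vertices. In any other node, delete a small side of order at most $\Lambda w$ and take a control subgraph of the remaining tangle. Its value is at least $y$.

Call such a node *rich* if all these control subgraphs have $\operatorname{gr}<y/K'$, and *flat* otherwise. By induction and Lemma 3.1, a rich node has towers of every width from $h$ to $y/L'$, after any such deletion. The tangle of a flat node agrees with that of a grid minor up to $y/(2K')$.

Suppose the pattern is complete and has $q/10$ rich nodes, or it is a grid and $q/10$ columns have a rich node in their middle third. Since $qy\ge q^{\varepsilon/5}\operatorname{val}(G)$, Lemma 5.2 gives the tower.

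Otherwise use (F1) to pass to a subcubic pattern in which every node has the tangle of a flat node. In the complete case take the graph $R_0$ from Section 7. In the grid case take a wall of side $\Omega(q)$, using the columns whose middle third is entirely flat. By (F2), Corollary 4.2, and interval selection, we obtain a tile frame of width $v=\Omega(y/K')$.

If one channel gives a scrambled pair, Theorem 7.1 applies, because $v^{1-\delta}/L\ge\operatorname{val}(G)/L'$. Otherwise we have a ribbon frame of width $\mu=v^{1-\delta}/K$. If its Euler genus is at least $\gamma$, Lemma 4.4 gives a cell at width $\mu/N_5^{O(1)}\ge800w$.

In the remaining case the pattern is a wall and the genus is below $\gamma$. Among $\gamma$ disjoint subwalls of side $\Omega(q/\gamma)$, one has the sphere as its surface. By (F4) and (E3),
$$\operatorname{gr}(G)=\Omega(q\mu/\gamma)\gtrsim\frac{\operatorname{val}(G)}{K'}\cdot\frac{q^{\varepsilon/5}}{k^\delta K}.$$
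Since $q\ge N_3/10$, this contradicts the hypothesis. ∎

## 9. Parameter choices and the general-graph theorem

Choose the scales in (1) from right to left. Every exponent of a scale in the preceding proofs is absolute or depends only on $\varepsilon$, apart from the displayed dependence on $\delta$ in Section 7. The depth of a tower and the number of iterations in Theorem 6.4 also depend on $N_0$. They affect only constants and powers of $\ell$, which every scale dominates for large $k$. Thus the choices are not circular.

*Proof of Theorem 1.2.* Pass to a subgraph of treewidth exactly $k$ and apply (E1). The resulting subcubic minor $G$ has $\operatorname{val}(G)\ge k^{1-5\varepsilon}$.

If $\operatorname{gr}(G)\ge\operatorname{val}(G)/K'$, it contains a grid of side $k^{1-6\varepsilon}$. Otherwise Theorem 8.3 gives a tower of width $k^{1-6\varepsilon}$. By Theorem 5.4, it contains every simple graph on $\Sigma$ with at most $k^{1-7\varepsilon}$ vertices. Replace $\varepsilon$ by $\varepsilon/7$. ∎

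*Proof of Theorem 1.1.* Apply Theorem 1.2 to the sphere. By (E3), either outcome gives all planar graphs on $\Omega(k^{1-\varepsilon})$ vertices. Adjust $\varepsilon$, and choose $C$ so that $k$ is large enough. ∎

## 10. The lower bound and the remaining gap

The clique $K_{n-1}$ shows that $f(H)\ge n-1$ for every $n$-vertex graph $H$. If $H$ has $\Omega(n)$ disjoint cycles, expanders of logarithmic girth raise this to $\Omega(n\log n)$; this is the argument of [RST94]. Together with Theorem 1.1,
$$\Omega(n\log n)\ \le\ \max_{H\text{ planar},\ |V(H)|=n}f(H)\ \le\ n^{1+o(1)}.$$

We have not determined whether the lower bound is tight. Our recursion loses a polylogarithmic factor at each level, and a power of the branching factor when it passes from grids to cells. Reaching $O(n\log n)$ would require avoiding both losses. We also leave open whether the minor in Theorem 1.1 can be found in polynomial time.
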